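\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\title{Polynomial expanders and rapid mixing over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a rational function over $\FF_p$ of bounded degree at least $2$. We prove that, for all but $p^{1/2+\varepsilon}$ values of $c$, the maps $x+1$ and $f(x)+c$ generate an expander. If $f$ is bijective, the Markov chain $X\mapsto f(X)+c\pm1$ mixes in $O(\log p)$ steps for all but as many $c$. For a bijective monomial $f$ and every $c$, it mixes in $\exp(O(\sqrt{\log p}))$ steps. The previous bound for such chains was $p^{1+o(1)}$.
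\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Throughout, $d\geq2$ is a fixed integer and $p$ is a large prime. Constants implied by $O(\cdot)$ depend only on $d$. For $\xi\in\FF_p$, we let $|\xi|$ be the absolute value of its representative in $(-p/2,p/2)$. Norms of functions are $\ell^2$-norms for the counting measure. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm.

\begin{defn}
Let $f\colon\FF_p\to\FF_p$ be a map.
\begin{enumerate}
\item We call $f$ \emph{nonlinear of degree at most $d$} if there is a rational function in $\FF_p(x)$, of degree between $2$ and $d$, that agrees with $f$ away from its poles. We denote this function by $f$ too.
\item We call $f$ \emph{$\kappa$-expanding} if every $A\subseteq\FF_p$ with $|A|\leq p/2$ satisfies
\[ |A\cup(A+1)\cup f(A)|\geq(1+\kappa)|A|. \]
\item For a probability measure $\nu$ on $\FF_p$, consider the Markov chain
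\[ X_{n+1}=f(X_n)+\zeta_n, \]
where the $\zeta_n$ are independent with law $\nu$. Its \emph{mixing time} $t(f,\nu)$ is the least $n$ such that the laws of $X_n$ from any two starting points are within $1/4$ in total variation.
\item We call $\nu$ \emph{non-degenerate} if it gives mass at least $1/3$ to each of two distinct points.
\end{enumerate}
\end{defn}

The uniform measures on $\{-1,0,1\}$ and on $\{-\gamma,\gamma\}$, $\gamma\neq0$, are non-degenerate. Here are our results.

\begin{thm}[Main Theorem]\label{thm:main}
For every $d\geq2$ and $\varepsilon>0$ there are $\kappa>0$ and $C,M,p_0\in\mathbb N$ with the following property. Let $p\geq p_0$ and let $f$ be nonlinear of degree at most $d$. Then each of the following holds for all but at most $p^{1/2+\varepsilon}$ values of $c\in\FF_p$.
\begin{enumerate}[(a)]
\item The map $f+c$ is $\kappa$-expanding.
\item $t(f+c,\nu)\leq C\log p$, if $f$ is a bijection and $\nu$ is a given non-degenerate measure.
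\item $t(f+c,\nu)\leq C\log p$, if $\nu$ is uniform on $\{0,\dotsc,M-1\}$. Here $f$ need not be a bijection.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:mono}
For every $d\geq2$ there are $C,p_0$ with the following property. Let $p\geq p_0$ and $f(x)=ax^d+c$, where $a\in\FF_p^\times$ and $c\in\FF_p$ are arbitrary. Then $f$ is $\exp(-C\sqrt{\log p})$-expanding. If $\gcd(d,p-1)=1$, then
\[ t(f,\nu)\leq\exp(C\sqrt{\log p}) \]
for every non-degenerate $\nu$.
\end{thm}

\begin{rem}
Chung, Diaconis and Graham \cite{CDG} discovered that doubling speeds up the simple random walk on $\FF_p$ from about $p^2$ steps to $O(\log p\log\log p)$. Chatterjee and Diaconis \cite{CD} proved that almost every bijection speeds it up to $O(\log p)$ steps, and raised the problem for algebraic maps such as inversion and cubing. The squaring map is studied in \cite{DHI}. For inversion, He, Pham and Xu \cite{HPX} obtained $O(\log p)$, using the expansion of $\mathrm{SL}_2(\FF_p)$ \cite{BG}. For maps of degree at least $2$ there is no such algebraic group. The best bound we know of is the almost linear bound $p^{1+o(1)}$ of He \cite{He}, obtained from exponential sums, while the expected order is $\log p$.

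Theorem~\ref{thm:main}(b) gives the expected order for every nonlinear bijection and almost every constant term. This order is optimal when $\nu$ has bounded support. Theorem~\ref{thm:mono} lowers the exponent from $1$ to $0$ for the cubing chain itself.
\end{rem}

\begin{rem}
By (a), the graph on $\FF_p$ with edges $\{x,x+1\}$ and $\{x,x^2+c\}$ is an expander for almost all $c$. We know of no earlier expanders defined by a bounded number of one-variable polynomials of bounded degree. For constructions from polynomial automorphisms in several variables see \cite{CK}.
\end{rem}

\begin{rem}
We do not identify the exceptional values of $c$, and we expect that there are none. In particular we do not prove the bound $O(\log p)$ for a prescribed map such as $x^3$. For that map our result is Theorem~\ref{thm:mono}.
\end{rem}

Nonlinearity cannot be dropped. This is in essence an observation of Klawe \cite{Kl}.

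\begin{prop}
For every $\kappa>0$ and all large $p$, no map $x\mapsto ax+b$ with $a\neq0$ is $\kappa$-expanding.
\end{prop}

\begin{proof}
The maps $x+1$ and $ax+b$ define an action on $\FF_p$ of the free metabelian group on two generators, which is amenable. Fix a F\o lner set $F$ that each generator moves by less than $\kappa|F|/2$ in symmetric difference. Push the counting measure on $F$ forward to $\FF_p$ along an orbit map. Some superlevel set $A$ of the resulting function has $0<|A|\leq|F|$ and $|A\cup(A+1)\cup(aA+b)|<(1+\kappa)|A|$.
\end{proof}

Part of our argument resembles the proof of the Elekes--Szab\'o theorem \cite{ES} by Chernikov and Starchenko \cite{CS}. They compose a relation with itself and isolate the \emph{popular} curves of the composite. Away from these curves a counting bound applies, and an abundance of them forces a group. We compose the relation $f(x')=f(x+i)+j$ with itself about $\log p$ times. B\'ezout's theorem handles the solutions off the popular curves. In place of the group configuration, a ramification argument shows that popular curves are scarce. It fails precisely in degree $1$, where the group is present. We do not use the theorem of \cite{CS} itself.

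The outcome is that a certain operator has only $p^{o(1)}$ large singular values. We remove these by the shift $c$ or, for monomials, by dilations. Counting large eigenvalues through traces and then playing the count against a multiplicity is the method of Sarnak and Xue \cite{SX}, also used in \cite{BG}.

Section~\ref{sec:op} derives expansion and mixing from one operator inequality. Section~\ref{sec:red} reduces that inequality to a dichotomy for finite sets of transcendental elements, which is proved in Section~\ref{sec:dich}.

\section{Bounds for averaging operators}\label{sec:op}

\begin{ass}
From now on $p$ is large in terms of $d$, and $f$ is nonlinear of degree at most $d$. In particular, every point of $\FF_p$ has at most $2d$ preimages under $f$.
\end{ass}

\subsection{Operators and exponential sums}
On $\ell^2(\FF_p)$ define
\[ (T_sg)(x)=g(x+s),\qquad (\Pi g)(x)=g(f(x)),\qquad E_M=\frac1M\sum_{s=0}^{M-1}T_s, \]
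where $1\leq M\leq p$. Then $\|\Pi\|\leq\sqrt{2d}$, and all these operators fix the constants. Let $P_0$ be the orthogonal projection onto the constants. Put $\omega=\exp(2\pi\sqrt{-1}/p)$ and $e_\xi(x)=p^{-1/2}\omega^{\xi x}$. The $e_\xi$ form an orthonormal basis that diagonalizes $T_s$ and $E_M$.

\begin{fact}[Weil; see \cite{MM}]
If $g\in\FF_p(x)$ is non-constant of degree $D<p$, then $|\sum_x\omega^{g(x)}|\leq2D\sqrt p$, the sum being over the $x\in\FF_p$ that are not poles of $g$.
\end{fact}

The function $\xi f(x)-\eta x$ is constant only for $\xi=\eta=0$. Hence
\begin{equation}\label{eq:weil}
|\langle\Pi e_\xi,e_\eta\rangle|=O(p^{-1/2})\quad\text{for }(\xi,\eta)\neq(0,0).
\end{equation}

\subsection{A criterion for expansion and mixing}

\begin{prop}\label{prop:crit}
Let $U=\Pi T_c$, so that $(Ug)(x)=g(f(x)+c)$. Suppose that
\begin{equation}\label{eq:crit}
\|(E_MU)^3E_M-P_0\|\leq\frac1{4d}.
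\end{equation}
Then:
\begin{enumerate}[(a)]
\item $f+c$ is $\kappa$-expanding with $1/\kappa=O(M)$;
\item $t(f+c,\nu)=O(M^2\log p)$ if $f$ is a bijection and $\nu(0),\nu(1)\geq1/3$;
\item $t(f+c,\nu)=O(\log p)$ if $\nu$ is uniform on $\{0,\dotsc,M-1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Suppose $0<|A|\leq p/2$ and $|A\cup(A+1)\cup(f(A)+c)|<(1+\kappa)|A|$. Each of the maps $x+1$ and $f(x)+c$ takes at most $2d\kappa|A|$ points of $A$ outside $A$. The operator $(E_MU)^3E_M$ is an average over words in these two maps. Each word has length at most $4M$ and uses $f+c$ three times, so its initial segments are at most $(2d)^3$-to-one. Hence each word takes $O(M\kappa|A|)$ points of $A$ outside $A$, and
\[ (1-O(M\kappa))|A|\leq\langle(E_MU)^3E_M1_A,1_A\rangle\leq\frac{|A|^2}p+\frac{|A|}{4d}\leq\frac58|A|. \]
Thus $1/\kappa=O(M)$.

(b) The transition operator is $P=UQ$ with $Q=\sum_s\nu(s)T_s$, and $U$ is unitary. Let $g$ be a unit vector of mean zero with $\|P^4g\|\geq1-\eta$, and put $g_r=P^rg$. For $0\leq r\leq3$,
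\[ \sum_s\nu(s)\|T_sg_r-Qg_r\|^2=\|g_r\|^2-\|g_{r+1}\|^2\leq2\eta. \]
So both $g_r$ and $T_1g_r$ are within $\sqrt{6\eta}$ of $Qg_r$. It follows that
\[ \|E_Mg_r-g_r\|=O(M\sqrt\eta),\qquad\|Ug_r-g_{r+1}\|=O(\sqrt\eta), \]
and therefore $\|(E_MU)^3E_Mg-g_3\|=O(M\sqrt\eta)$. Since $P_0g=0$ and $\|g_3\|\geq1-\eta$, inequality \eqref{eq:crit} gives $1/\eta=O(M^2)$.

So $P^4$ and its adjoint have norm at most $1-\eta_0$ on the invariant subspace of functions of mean zero, where $1/\eta_0=O(M^2)$. Apply powers of the adjoint to a difference of two point masses, and use $\|\cdot\|_1\leq\sqrt p\,\|\cdot\|$.

(c) Now $P=UE_M$ and $P^4=U(E_MU)^3E_M$. As $UP_0=P_0$, we get $\|P^4-P_0\|\leq1/2$. The adjoint of $P^4$ preserves the functions of mean zero, and has norm at most $1/2$ on them. Conclude as in (b).
\end{proof}

\begin{rem}\label{rem:scale}
Suppose that $\nu$ gives mass at least $1/3$ to $s$ and to $s+\gamma$, where $\gamma\neq0$. Dividing the chain by $\gamma$ replaces $f(x)$ by $f(\gamma x)/\gamma$ and $c$ by $(c+s)/\gamma$, and moves the two atoms to $0$ and $1$. This preserves the degree, bijectivity and the class of monomials. So in Theorems~\ref{thm:main} and~\ref{thm:mono} we may assume $\nu(0),\nu(1)\geq1/3$.
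\end{rem}

\section{Reducing the Main Theorem to a dichotomy for finite sets}\label{sec:red}

\subsection{The operator $K_L$}
For $1\leq L\leq p$, let $\Phi_L$ be the orthogonal projection onto the span of the $e_\xi$ with $|\xi|\leq p/(10L)$, and put
\[ K_L=\Phi_L\Pi\Phi_L. \]
This operator does not depend on $c$, and $K_LP_0=P_0$. The eigenvalue of $E_M$ at $e_\xi$, $\xi\neq0$, has absolute value at most $p/(2M|\xi|)$. Hence $\|E_M-\Phi_LE_M\Phi_L\|\leq5L/M$. Writing $S_c=T_cE_M$, we obtain
\begin{equation}\label{eq:approx}
\|(E_MU)^3E_M-E_MK_LS_cK_LS_cK_LS_c\|=O(L/M).
\end{equation}

Both of our theorems will be deduced from the following one.

\begin{thm}\label{thm:rank}
There is $L_0=L_0(d)$, and for each $0<\delta<1$ there is $C_\delta=C(d,\delta)$, such that for $L_0\leq L\leq p$ the operator $K_L$ has at most $p^{C_\delta/\log L}$ singular values greater than $\delta$.
\end{thm}

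\subsection{Almost all shifts}

\begin{prop}\label{prop:shift}
Let $0<\delta,\varepsilon<1$. There is $L=L(d,\delta,\varepsilon)$ such that, for $p$ large in terms of $d,\delta,\varepsilon$ and any given $M\leq p$,
\[ \|K_LS_cK_LS_cK_L-P_0\|=O(\delta) \]
for all but at most $p^{1/2+\varepsilon}$ values of $c$.
\end{prop}

\begin{proof}
Choose $L\geq\max(L_0,\delta^{-2})$ with $C_\delta/\log L\leq\varepsilon/4$, and write $K=K_L$. Let $W$ be spanned by the left and right singular vectors of $K$ whose singular values exceed $\delta$. Let $P_W$ be the orthogonal projection onto $W$. By Theorem~\ref{thm:rank},
\[ \dim W\leq2p^{\varepsilon/4},\qquad\|K-P_WK\|\leq\delta,\qquad\|K-KP_W\|\leq\delta. \]
Put $u_\xi=P_We_\xi$, so that $\sum_\xi\|u_\xi\|^2=\dim W$. The set
\[ \Lambda=\{0\}\cup\{\xi:\|u_\xi\|^2\geq p^{-1/2+\varepsilon/2}\} \]
has at most $1+2p^{1/2-\varepsilon/4}$ elements. Let $P_\Lambda$ be the orthogonal projection onto the span of the $e_\xi$, $\xi\in\Lambda$. It commutes with $S_c$.

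If $q_\xi$ is the eigenvalue of $E_M$ at $e_\xi$, then
\[ P_WS_c(1-P_\Lambda)P_W=\sum_{\xi\notin\Lambda}\omega^{c\xi}q_\xi\,u_\xi u_\xi^*. \]
By orthogonality of characters,
\[ \frac1p\sum_{c\in\FF_p}\|P_WS_c(1-P_\Lambda)P_W\|_{\HS}^2\leq\sum_{\xi\notin\Lambda}\|u_\xi\|^4\leq2p^{-1/2+3\varepsilon/4}. \]
So $\|P_WS_c(1-P_\Lambda)P_W\|\leq\delta$ for all but $2\delta^{-2}p^{1/2+3\varepsilon/4}\leq p^{1/2+\varepsilon}$ values of $c$. Fix a $c$ for which this holds. Then $\|KS_c(1-P_\Lambda)K\|=O(\delta)$. Using this twice, we get
\[ \|KS_cKS_cK-KS_c(P_\Lambda KP_\Lambda)S_cK\|=O(\delta). \]

In the basis $(e_\xi)$, the $(0,0)$ entry of $K$ is $1$. By \eqref{eq:weil}, all other entries are $O(p^{-1/2})$. Therefore
\[ \|P_\Lambda KP_\Lambda-P_0\|=O(|\Lambda|p^{-1/2})=O(p^{-\varepsilon/4}). \]
Finally $KS_cP_0S_cK=P_0K$, and by \eqref{eq:weil} again,
\[ \|P_0K-P_0\|^2=\sum_{0<|\xi|\leq p/(10L)}|\langle\Pi e_\xi,e_0\rangle|^2=O(1/L)=O(\delta^2).\qedhere \]
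\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:rank}]
We may assume $\varepsilon<1$. Take $\delta$ small in terms of $d$, take $L$ from Proposition~\ref{prop:shift}, and put $M=\lceil L/\delta\rceil$. By \eqref{eq:approx}, inequality \eqref{eq:crit} holds for all but $p^{1/2+\varepsilon}$ values of $c$. Apply Proposition~\ref{prop:crit} and Remark~\ref{rem:scale}.
\end{proof}

\subsection{Monomials}
For a monomial, a single large singular value produces many others.

\begin{prop}\label{prop:dil}
Let $f(x)=ax^d$ with $a\neq0$, and let $0<\delta<1$. There is $C=C(d,\delta)$ such that, for $p$ large in terms of $d$ and $\delta$, some $L\leq\exp(C\sqrt{\log p})$ satisfies $\|K_L-P_0\|\leq2\delta$.
\end{prop}

\begin{proof}
Put $N=\lceil\exp(2\sqrt{C_\delta\log p})\rceil$ and $L=N^{d+1}$. By Theorem~\ref{thm:rank} we can write $K_N=K'+K''$, where $\|K''\|\leq\delta$, $\|K'\|\leq\sqrt{2d}$, and $K'$ has rank at most $N^{1/4}$.

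Suppose that $\|K_L-P_0\|>2\delta$. Since $K_L-P_0=K_L(1-P_0)$, there is a unit vector $h$, spanned by the $e_\xi$ with $0<|\xi|\leq p/(10L)$, such that $\|\Phi_L\Pi h\|>2\delta$. For each prime $u\leq N$ put $h_u(y)=h(u^dy)$. This is a unit vector in the range of $\Phi_N$, and
\[ (\Pi h_u)(x)=h(a(ux)^d)=(\Pi h)(ux). \]
The substitution $x\mapsto ux$ sends $e_\xi$ to $e_{u\xi}$, so it maps the range of $\Phi_L$ into that of $\Phi_N$. Hence $\|K_Nh_u\|>2\delta$, and so $\|K'h_u\|>\delta$.

Regard frequencies as integers in $(-p/2,p/2)$. Multiplying the frequencies of $h$ by $u^d$ keeps them in this interval, so the frequencies of $h_u$ are nonzero multiples of $u$. A nonzero integer in the interval has at most $\log_2p$ prime divisors. By the Cauchy--Schwarz inequality, every vector $v$ therefore satisfies
\[ \sum_u|\langle h_u,v\rangle|^2\leq\|v\|^2\log_2p. \]
Applying this to the right singular vectors of $K'$ gives
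\[ \delta^2\,\#\{\text{primes }u\leq N\}\leq\sum_u\|K'h_u\|^2\leq\|K'\|_{\HS}^2\log_2p\leq2dN^{1/4}\log_2p. \]
This is false for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}, assuming Theorem~\ref{thm:rank}]
Take $\delta$ small in terms of $d$, take $L$ from Proposition~\ref{prop:dil}, and put $M=\lceil L/\delta\rceil$. By \eqref{eq:approx}, inequality \eqref{eq:crit} holds for every $c$. Apply Proposition~\ref{prop:crit} and Remark~\ref{rem:scale}.
\end{proof}

\subsection{Closed chains and popular curves}
Let $k$ be an algebraic closure of $\FF_p$. Let $\Omega$ be an algebraic closure of the rational function field $k(\tau)$, and put $\Omega^\circ=\Omega\setminus k$. The rational function $f$ maps $\Omega^\circ$ to itself and is at most $d$-to-one there. Translations by elements of $k$ also act on $\Omega^\circ$.

We will deduce Theorem~\ref{thm:rank} from the following dichotomy.

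\begin{thm}\label{thm:dich}
There is $D=D(d)$ such that every non-empty finite set $X\subseteq\Omega^\circ$ contains a point $x$ for which at least one of the following holds.
\begin{enumerate}[(a)]
\item At most $D$ points $x'\in X$ satisfy $x'-x\in k$.
\item At most $D$ points $x'\in X$ satisfy $f(x')-f(x)\in k$.
\end{enumerate}
\end{thm}

The formulas defining $E_L$ and $\Pi$ also define operators on $\ell^2(\Omega^\circ)$. Let $\widetilde B$ be the operator $E_L\Pi E_L$ on that space.

\begin{claim}\label{cl:norm}
$\|\widetilde B\|^2\leq4dD/L$.
\end{claim}

\begin{proof}
Let $g,h$ be finitely supported unit vectors, and let $X$ be the support of $E_L^*h$. Remove the points of $X$ one at a time, applying Theorem~\ref{thm:dich} to what remains. Put a point in $X_1$ if it satisfies (a) when it is removed, and in $X_2$ otherwise. Then each coset of $k$ contains at most $D$ points of $X_1$, and contains $f(x)$ for at most $D$ points $x\in X_2$.

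By the Cauchy--Schwarz inequality,
\[ |(E_L^*h)(x)|^2\leq\frac1L\sum_{z\in x+k}|h(z)|^2,\qquad|(\Pi E_Lg)(x)|^2\leq\frac1L\sum_{z\in f(x)+k}|g(z)|^2. \]
Hence $\|1_{X_1}E_L^*h\|^2\leq D/L$ and $\|1_{X_2}\Pi E_Lg\|^2\leq D/L$. Splitting the sum $\langle\widetilde Bg,h\rangle=\langle\Pi E_Lg,E_L^*h\rangle$ between $X_1$ and $X_2$, we obtain
\[ |\langle\widetilde Bg,h\rangle|\leq(\sqrt d+1)\sqrt{D/L}.\qedhere \]
\end{proof}

Let $m\geq1$, and let $w=(i_t,j_t)_{t\in\ZZ/m\ZZ}$ be a word of pairs from $\FF_p$. Define the variety $Z_w$ of \emph{closed chains} $(x_t)_{t\in\ZZ/m\ZZ}$ by the equations
\[ f(x_{t+1})=f(x_t+i_t)+j_t\qquad(t\in\ZZ/m\ZZ), \]
where no $x_t$ or $x_t+i_t$ is allowed to be a pole. The projection of $Z_w$ to the $x_0$-line has finite fibres. So each irreducible component of $Z_w$ over $k$ is either a point or a curve dominating that line. We call these curves \emph{popular}. Let $n(w)$ be the number of points of $Z_w(\Omega)$ with $x_0=\tau$. It is the sum of the separable degrees of the popular curves over the $x_0$-line, and is unchanged if $\tau$ is replaced by another element of $\Omega^\circ$.

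\begin{claim}\label{cl:bez}
$|Z_w(\FF_p)|\leq p\,n(w)+(2d)^m$.
\end{claim}

\begin{proof}
The popular curves have at most $n(w)$ points above each value of $x_0$. After clearing denominators, the other points are isolated solutions of $m$ equations of degree at most $2d$. By B\'ezout's inequality there are at most $(2d)^m$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}, assuming Theorem~\ref{thm:dich}]
Let $\Pi_0$ be obtained from $\Pi$ by setting $(\Pi_0g)(x)=0$ at the poles of $f$, and put $B=E_L\Pi_0E_L$ on $\ell^2(\FF_p)$. Choose $w$ at random, with the $i_t,j_t$ independent and each distributed as the difference of two independent uniform elements of $\{0,\dotsc,L-1\}$. Expanding the products gives
\[ \Tr(BB^*)^m=\mathbb E_w|Z_w(\FF_p)|,\qquad\langle(\widetilde B\widetilde B^*)^m1_{\{\tau\}},1_{\{\tau\}}\rangle=\mathbb E_w\,n(w). \]
By Claims~\ref{cl:norm} and~\ref{cl:bez},
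\[ \Tr(BB^*)^m\leq p\,(4dD/L)^m+(2d)^m. \]
Put $L_0=(4dD)^2$ and $m=\lceil2\log p/\log L\rceil\leq3\log p/\log L$. The first term is then at most $pL^{-m/2}\leq1$. So $B$ has at most $2(32d/\delta^2)^m$ singular values greater than $\delta/4$.

For $|\xi|\leq p/(10L)$, the eigenvalue of $E_L$ at $e_\xi$ has real part at least $\cos(\pi/5)>1/2$. Thus $\Phi_L=RE_L=E_LR$ for an operator $R$ with $\|R\|\leq2$. Since $\Pi-\Pi_0$ has rank at most $d$, so does $K_L-RBR$. The number of singular values of $K_L$ greater than $\delta$ is therefore at most
\[ d+2(32d/\delta^2)^m\leq(64d^2/\delta^2)^m. \]
We may take $C_\delta=3\log(64d^2/\delta^2)$.
\end{proof}

\section{Dichotomy for sets of transcendental elements}\label{sec:dich}

It remains to prove Theorem~\ref{thm:dich}. If it failed, we could build an infinite chain inside $X$ while avoiding a bounded number of choices at each step. We show that the fields generated by such a chain grow strictly. The argument is related to the proofs that translations and powers generate free groups \cite{Wh,Co}, but it has to work in characteristic $p$ and for an arbitrary $f$.

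Let $\Sigma\subseteq\mathbb P^1(k)$ consist of the critical values of $f$, together with $\infty$ and $f(\infty)$. Since $p>d$, the map $f$ is tamely ramified. By the Riemann--Hurwitz formula its total ramification is $2\deg f-2$, and one fibre contributes at most $\deg f-1$. So $|\Sigma|\leq2d$, and, as $\deg f\geq2$, there are at least two critical values. Fix a critical point $\rho\in\mathbb P^1(k)$ whose value $\sigma=f(\rho)$ is finite. We use the convention $\infty+j=\infty$.

\begin{defn}
A pair $(i,j)\in k^2$ is \emph{bad} if there are distinct $a,b\in k$ such that
\[ f(a)=f(b)\in k,\qquad f(a+i)+j\in\Sigma,\qquad f(b+i)+j\in\Sigma. \]
\end{defn}

\begin{lem}\label{lem:bad}
There is $D_0=D_0(d)$ such that:
\begin{enumerate}
\item for each $j$, at most $D_0$ values of $i$ make $(i,j)$ bad;
\item for all but at most $D_0$ values of $i$, at most $D_0$ values of $j$ make $(i,j)$ bad.
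\end{enumerate}
\end{lem}

\begin{proof}
Fix $j$. The points $a'=a+i$ and $b'=b+i$ lie in $f^{-1}(\Sigma-j)$, which has at most $2d^2$ elements. Given $a'\neq b'$, the element $i$ is a zero of the rational function $f(a'-T)-f(b'-T)$. This function is nonzero, since a non-constant rational function invariant under a nonzero translation has degree at least $p$. It has at most $2d$ zeros, and (1) follows.

The set of bad pairs is constructible. By quantifier elimination for algebraically closed fields, which is uniform in the characteristic, its complexity is bounded in terms of $d$. By (1) it has dimension at most $1$, so it lies on a plane curve of bounded degree. This gives (2).
\end{proof}

\begin{defn}
A \emph{reduced chain} of length $n\geq1$ is a sequence
\[ y_0;\ x_1,y_1;\ \dotsc;\ x_{n-1},y_{n-1};\ x_n \]
of elements of $\Omega^\circ$ with the following properties.
\begin{enumerate}[(i)]
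\item For $0\leq t<n$, the element $j_t=f(x_{t+1})-f(y_t)$ lies in $k$, and neither $\sigma+j_t$ nor $\sigma-j_t$ lies in $\Sigma$.
\item For $0<t<n$, the element $i_t=y_t-x_t$ lies in $k$, and neither $(i_t,j_t)$ nor $(-i_t,-j_{t-1})$ is bad.
\end{enumerate}
Its \emph{fields} are $F_0=k(y_0)$ and $F_t=k(x_t)$ for $1\leq t\leq n$.
\end{defn}

An initial segment of a reduced chain that ends at some $x_t$ is reduced. The reverse of a reduced chain is also reduced, since reversal exchanges the two conditions in (i) and the two conditions in (ii).

\begin{prop}\label{prop:grow}
The fields of a reduced chain of length $n$ satisfy
\[ F_0\not\subseteq F_1\cdots F_n\qquad\text{and}\qquad F_n\not\subseteq F_0\cdots F_{n-1}. \]
\end{prop}

\begin{proof}
We use induction on $n$, assuming both statements for all shorter chains. By reversal, it suffices to prove the first.

Put $\pi=y_0-\rho$, or $\pi=1/y_0$ if $\rho=\infty$. Then $F_0=k(\pi)\subseteq k((\pi))$. The element $z=f(y_0)-\sigma$ has order $e\geq2$ in $\pi$, because $\rho$ is critical. Regard $k[[z]]$ as a subring of $k[[\pi]]$, and call an element of $k[[z]]$ \emph{regular} if its constant term is not in $\Sigma$. If $v$ is regular, its constant term has $\deg f$ distinct finite preimages under $f$. By Hensel's lemma, the equation $f(T)=v$ then has $\deg f$ roots in $k[[z]]$, with pairwise distinct constant terms.

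We extend the inclusion $F_0\subseteq k((\pi))$, step by step, to a $k$-embedding $\phi$ of $F_0\cdots F_n$ into $k((\pi))$. At step $t$, for $1\leq t\leq n$, the embedding is already defined on $F_0\cdots F_{t-1}$, which contains $f(x_t)$. We arrange that $\phi(f(x_t))$ is regular. For $t=1$ this holds by (i), since $f(x_1)=z+\sigma+j_0$.

Suppose that $\phi(f(x_t))$ is regular. The minimal polynomial of $x_t$ over $F_0\cdots F_{t-1}$ divides the numerator of $f(T)-f(x_t)$. So its image under $\phi$ splits over $k[[z]]$, and the roots have distinct constant terms. Each root gives an extension of $\phi$ to $F_0\cdots F_t$. If $t=n$, choose any of them.

If $t<n$, the induction hypothesis for the initial segment of length $t$ gives $x_t\notin F_0\cdots F_{t-1}$. So there are at least two roots. Their constant terms $a\neq b$ satisfy $f(a)=f(b)\in k$. As $(i_t,j_t)$ is not bad, one of them, say $a$, satisfies $f(a+i_t)+j_t\notin\Sigma$. Let $\phi(x_t)$ be the corresponding root. Since $\infty\in\Sigma$, the point $a+i_t$ is not a pole. Hence
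\[ \phi(f(x_{t+1}))=f(\phi(x_t)+i_t)+j_t \]
lies in $k[[z]]$ and is regular, as required.

In the end $\phi(x_t)\in k[[z]]$ for all $1\leq t\leq n$, so $\phi(F_1\cdots F_n)\subseteq k((z))$. Every nonzero element of $k((z))$ has order in $\pi$ divisible by $e$. Therefore $\pi\notin F_1\cdots F_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Put $D=d(D_0+4d)+2D_0$, and suppose that no point of $X$ satisfies (a) or (b). Let $I\subseteq k$ be the set of at most $D_0$ exceptional values in Lemma~\ref{lem:bad}(2). Starting from any $y_0\in X$, we construct reduced chains in $X$ of every length, each extending the previous one, with all $i_t\notin I$.

Suppose that $y_t$ has been chosen. Condition (i) excludes at most $4d$ values of $j_t$. If $t>0$, then $i_t\notin I$, so the requirement that $(i_t,j_t)$ is not bad excludes at most $D_0$ more. Each value of $j_t$ corresponds to at most $d$ choices of $x_{t+1}$. Since (b) fails at $y_t$, a suitable $x_{t+1}\in X$ exists.

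Next we require that $i_{t+1}\notin I$ and that $(-i_{t+1},-j_t)$ is not bad. By Lemma~\ref{lem:bad}(1), this excludes at most $2D_0$ values of $i_{t+1}$. Since (a) fails at $x_{t+1}$, a suitable $y_{t+1}\in X$ exists.

By Proposition~\ref{prop:grow}, the elements $x_1,x_2,\dotsc$ are pairwise distinct. This contradicts the finiteness of $X$.
\end{proof}

This proves Theorem~\ref{thm:rank}, and with it Theorems~\ref{thm:main} and~\ref{thm:mono}.

\end{document}
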